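\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ein}{Ein}
\newcommand{\ach}{\widehat{\mathrm{ch}}}
\newcommand{\aTd}{\widehat{\mathrm{Td}}}
\newcommand{\ACH}{\widehat{\mathrm{CH}}}
\newcommand{\ac}{\widehat{c}_1}
\newcommand{\XX}{\mathcal X}
\newcommand{\BS}{\mathcal S}
\newcommand{\OO}{\mathcal O}
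\newcommand{\ZZ}{\mathcal Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\sH}{\mathsf H}
\newcommand{\sw}{\mathsf w}
\newcommand{\se}{\mathsf e}
\newcommand{\db}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\rel}{\mathrm{rel}}
\newcommand{\ov}{\overline}

\title{\textsc{An arithmetic Grothendieck-Riemann-Roch theorem in all degrees for pointed curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\footnotesize
\textsc{Abstract.-} We consider a generically smooth pointed curve over a regular arithmetic variety of any dimension, and attach analytic torsion forms to the hyperbolic metrics of its punctured fibres. We then compute the whole arithmetic Chern character of the direct image of $\xi\otimes\omega(\sigma_1+\ldots+\sigma_n)^{-m}$, for a hermitian vector bundle $\xi$ and $m\geq0$. The contribution of each cusp is explicit, and involves the $R$-genus of its cotangent line. In degree one, for $\xi$ trivial and $m=0$, this is the arithmetic Riemann-Roch formula of Freixas i Montplet. As an application we lift Mumford's formula for the Chern character of the Hodge bundle to the arithmetic Chow ring.

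\textsc{R\'esum\'e.-} Nous d\'emontrons un th\'eor\`eme de Grothendieck-Riemann-Roch arithm\'etique en tout degr\'e pour les courbes point\'ees munies de la m\'etrique hyperbolique, sur une base de dimension quelconque. La contribution des cusps est explicite. Nous en d\'eduisons une formule de Mumford arithm\'etique.\par}

\tableofcontents

\section{Introduction}
Let $\BS$ be an arithmetic variety, that is, a regular scheme, flat and quasi-projective over $\mathbb Z$. Let $\pi:\XX\to\BS$ be a flat projective morphism of arithmetic varieties whose fibres in characteristic zero are smooth, geometrically connected curves of genus $g$. Let $\sigma_1,\ldots,\sigma_n$ be disjoint sections, with $2g-2+n>0$. Put $D=\sum_j\sigma_j$, $\omega=\omega_{\XX/\BS}$ and $L=\omega(D)$. The hyperbolic metrics of the punctured complex fibres give $L$ a metric, which is singular along $D$. They also give Wolpert's metric to the cotangent lines $\psi_j=\sigma_j^*\omega$. We obtain classes
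\[
\widehat\psi_j=\ac(\ov\psi_j),\qquad \widehat\kappa_p=\pi_*\big(\ac(\ov L)^{p+1}\big)\in\ACH^p(\BS)_{\mathbb Q}.
\]

When $n=0$ the metrics are smooth, and the theorem of Gillet-R\"ossler-Soul\'e \cite{GRS} computes the arithmetic Chern character of a direct image in every degree. It involves the torsion forms of Bismut-K\"ohler \cite{BK}. For $n>0$ it does not apply. Freixas i Montplet \cite[Th.~A]{F1} found the substitute in degree one, for stable curves over arithmetic rings of dimension at most one: an expression for $\widehat\kappa_1$ in terms of the $\widehat\psi_j$ and of the determinant of the Hodge bundle, metrized by means of the Selberg zeta function. The later extensions that we know of, recalled below, also concern the determinant of the cohomology.

This article treats all degrees, over bases of any dimension. We define a torsion form $T(\ov E)$ by the formula of Bismut-K\"ohler, taking finite parts of the traces, which diverge at the cusps (Definition \ref{def:torsion}). To state the result, put $H_p=1+\frac12+\ldots+\frac1p$ and
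\begin{gather*}
\td(x)=\frac{x}{1-e^{-x}},\qquad \eta(x)=\frac1x-\frac1{e^x-1},\\
R(x)=\sum_p r_px^p=\sum_{p\text{ odd}}\big(2\zeta'(-p)+H_p\zeta(-p)\big)\frac{x^p}{p!}.
\end{gather*}
The last series is the $R$-genus of Gillet-Soul\'e \cite{GS2}. The class $\mathcal N=\aTd(\pi)\td(-\ac(\ov\omega))^{-1}$ does not depend on the smooth metric chosen on $\omega$, and equals $1$ if $\pi$ is smooth. We set $\aTd_{\log}=\mathcal N\td(-\ac(\ov L))$.

\begin{theoremA}
Let $\ov\xi$ be a smooth hermitian vector bundle on $\XX$, $m\geq0$ an integer and $\ov E=\ov\xi\otimes\ov L^{-m}$. Suppose that the $R^i\pi_*E$ are locally free on $\BS_{\mathbb Q}$, and give them their $L^2$ metrics. Then
\begin{align*}
\ach(R\pi_*\ov E)-a(T(\ov E))={}&\pi_*\big(\ach(\ov E)\aTd_{\log}\big)-a\Big(\pi_*\big(\ch(E)(\td\cdot R)(-c_1(L))\big)\Big)\\
&+\sum_{j=1}^n\ach(\sigma_j^*\ov\xi)\Big(\eta(\widehat\psi_j)+a\big(\Phi_m(c_1(\psi_j))\big)\Big)
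\end{align*}
in $\ACH^*(\BS)_{\mathbb Q}$, where
\[
\Phi_m(x)=\Big(m+\frac12\Big)R(x)+\frac12\log\big(2^m(2m+1)\big).
\]
\end{theoremA}

For $\xi=\OO$ and $m=0$, the part of degree one is the formula of \cite{F1}, with the same constant (Remark \ref{rem:one}). The terms involving $R$ and $\Phi_m$ are closed forms, so no curvature computation can detect them.

The proof has two parts. We first close each cusp with a very small cap, and compare the family with a bundle of surfaces of revolution having the same cusp. The difference of the two torsion forms converges when the cap shrinks. By letting the size of the cap depend on a parameter in $\CC^*$, we pass to the limit modulo $\mathrm{Im}\,\partial+\mathrm{Im}\,\db$, although this subspace need not be closed. This proves the theorem with an unknown universal series in place of $\Phi_m$. We then apply the result to a sphere with two cusps and to its double cover. This yields a functional equation whose only solution is $\Phi_m$.

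The natural application is to the bundles $\mathbb E_m=\pi_*(\omega\otimes L^m)$ of cusp forms of weight $2m+2$, with their Petersson metrics. Suppose that the pointed curve is stable, and let $\iota:Z\to\XX$ be the scheme of nodes. It is regular of codimension two and has no point of characteristic zero. If $\psi_\pm$ are the Chern roots of its conormal bundle, put $\Delta_p=\pi_*\iota_*\big((\psi_+^p+\psi_-^p)/(\psi_++\psi_-)\big)$ for $p$ odd, and $\Delta_p=0$ for $p$ even. Write $\kappa_p$ and $\psi_j$ also for the cohomology classes underlying $\widehat\kappa_p$ and $\widehat\psi_j$.

\begin{theoremB}
Let the pointed curve be stable, $m\geq0$ and $p\geq2$. Let $T^{(p-1)}$ be the component of type $(p-1,p-1)$ of $T(\ov L^{-m})$. Then
\begin{align*}
\ach_p(\ov{\mathbb E}_m)={}&\frac{B_{p+1}(m+1)}{(p+1)!}\,\widehat\kappa_p+\frac{B_{p+1}}{(p+1)!}\Big(\Delta_p-\sum_j\widehat\psi_j^{\,p}\Big)+(-1)^{p+1}a(T^{(p-1)})\\
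&+a\Big(\kappa_{p-1}\sum_{i=1}^{p}\frac{r_iB_{p-i}(m+1)}{(p-i)!}-\Big(m+\frac12\Big)r_{p-1}\sum_j\psi_j^{p-1}\Big),
\end{align*}
where $B_i(\cdot)$ and $B_i$ are the Bernoulli polynomials and numbers.
\end{theoremB}

The underlying identity in the Chow ring is due to Mumford \cite{Mum}, and to Bini \cite{Bini} for general $m$.

Several works are close to ours. In degree one, the theorem of \cite{F1} was extended to all $m$ in \cite{F2}, and to elliptic fixed points by Freixas i Montplet and von Pippich \cite{FP}. Finski \cite{Fi} treated the Quillen metric of $\xi\otimes L^{-m}$ for general metrics with cusps. In higher degrees, Albin and Rochon \cite{AR} generalized the local index theorem of Takhtajan-Zograf \cite{TZ}. Theirs is an identity of differential forms with a $d$-exact remainder, and it contains a term corresponding to $\eta$.

We borrow several ideas. Modifying the metric deep in a cusp and comparing with a model is the method of \cite{FP} and \cite{Fi} for determinants. The use of relative heat traces follows M\"uller \cite{Mu}. The description of the torsion of a family of revolution is an instance of the formalism of Bismut-Goette \cite{BG}. Integration over an auxiliary complex parameter is the device of \cite{BGS} for Bott-Chern classes.

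As in \cite{F1} and \cite{GRS}, the fibres are assumed smooth in characteristic zero. We do not extend the formula across the boundary of $\ov{\mathcal M}_{g,n}(\CC)$, and we do not allow elliptic fixed points.

Section \ref{s:conv} contains the definitions. Section \ref{s:rev} deals with families of revolution, and Section \ref{s:deg} with shrinking caps. In Section \ref{s:err} we show that the error term is universal. We compute it and prove Theorem A in Section \ref{s:cusp}. Theorem B is proved in Section \ref{s:mum}.

\section{Conventions and notations}\label{s:conv}
We fix $m\geq0$ and put $c=m+\frac12$. The letters $C$ and $c_0$ denote positive constants that may change from line to line. We write $X$, $S$ for the complex points of $\XX$, $\BS$, and $dd^c=\frac{i}{2\pi}\partial\db$. Congruence of currents modulo $\mathrm{Im}\,\partial+\mathrm{Im}\,\db$ is denoted by $\equiv$. On smooth forms this is the usual relation \cite[Th.~1.2.2]{GS1}. Hence $a(\cdot)$ makes sense on currents congruent to smooth forms.

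A \emph{K\"ahler fibration} on a family of curves is a closed real $(1,1)$-form $\Omega$ that is positive on the fibres. It defines a metric on the fibres by $\Omega=\frac{i}{2\pi}\|\partial_z\|^2dz\wedge d\ov z$. All $L^2$ products are taken with the volume form $\Omega$. These are the normalizations of \cite{F1} and \cite{GRS}.

\begin{definition}\label{def:cusped}
Put $F_0(t)=\log(2/t^2)$. A \emph{cusped family} consists of:
\begin{itemize}
\item[--] a proper holomorphic submersion $\pi:X\to S$ of relative dimension one, disjoint sections $\sigma_j$ with sum $D$, and smooth metrics on their normal bundles $N_j=\psi_j^{-1}$;
\item[--] diffeomorphisms $q$ over $S$, from disjoint neighbourhoods $V_j$ of the sections onto the disc bundles $\{\log\|z\|^2<-20\}\subset N_j$, holomorphic on the fibres and tangent to the identity along $\sigma_j$;
\item[--] a K\"ahler fibration $\Omega$ on $X\setminus D$;
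\item[--] a holomorphic vector bundle $E$ on $X$, with $\dim H^i(X_s,E)$ locally constant, and a smooth metric $h$ on $E$ over $X\setminus D$.
\end{itemize}
With $t=\log\|q\|^2$, we require that on $V_j$
\[
\Omega=dd^cF_0(t)+\beta,\qquad h=e^{mF_0(t)}h^\circ,
\]
where $\beta$ and $h^\circ$ are smooth across $\sigma_j$, and $\beta$ vanishes on the fibres. We put $x_j=c_1(\ov\psi_j)$, $\beta_j=\sigma_j^*\beta$ and $\ov E_j=\sigma_j^*(E,h^\circ)$.
\end{definition}

The function $\tau=F_0'(t)=2/|t|$ is the area enclosed by a horocycle. The fibre metric gives $L=\omega(D)$ a metric with $\|dq/q\|^2=e^{-F_0}$. The $L^2$ metrics on $H^0(X_s,E)$ and on $H^1(X_s,E)^\vee=H^0(X_s,\omega\otimes E^\vee)$ are finite. They are smooth in $s$, as one sees by integrating in the coordinate $q$.

The situation of Theorem A is of this kind, with $\Omega=c_1(\ov L)$. The canonical coordinate at a hyperbolic cusp is unique up to rotation. It thus defines both Wolpert's metric and a map $q$, whose image is large enough by Shimizu's lemma. By the theory of Ahlfors-Bers $q$ is smooth in the base variables (see \cite{W}), and Cauchy's formula extends this across $\sigma_j$. The form $\beta$ is the Chern form of the smooth metric $\|dq/q\|=1$ on $L$. For this metric the residue is an isometry of $\sigma_j^*L$ with the trivial line. Therefore $\beta_j=0$ and $\ov E_j=\sigma_j^*\ov\xi$.

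We come to the torsion form. The $\Omega$-orthogonal of the fibres is a horizontal distribution. Together with the Chern connections, it defines a unitary connection $\nabla$ on the bundle of $E$-valued $(0,*)$-forms along the fibres. Let $\Omega^H$ be the horizontal part of $\Omega$, $\mathsf h=2\pi i\,\Omega^H$, and $N_V$ the operator given by the vertical degree. With $\db$ the fibrewise operator, put $\Box=(\db+\db^*)^2$ and
\begin{equation}\label{eq:B}
\mathsf B=\nabla+\db+\db^*+\tfrac12[\db^*-\db,\mathsf h],\qquad \sH=\mathsf B^2,\qquad \mathsf N=N_V-\mathsf h.
\end{equation}
These are the superconnection and the number operator of \cite{BK} at time $1$. We have used that the curvature of the horizontal distribution is the hamiltonian field of $\Omega^H$, up to a constant \cite[II, \S1]{BGS}. The usual rescaling expresses their supertrace at time $u$ as
\[
\theta(u)=\sum_p(2\pi iu)^{-p}\Tr_s\big[\mathsf Ne^{-u\sH}\big]^{(p,p)}.
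\]
For a cusped family, $\Tr_s$ is understood as follows. The integral of the supertrace of the kernel on the diagonal, with the regions $\tau<\tau_0$ removed, will be shown to have the form $A_0+A_1\log\tau_0+o(1)$ as $\tau_0\to0$. We keep $A_0$.

Call a function of $u>0$ \emph{admissible} if at infinity it is a Laurent polynomial plus $O(e^{-c_0u})$, and at $0$ it is a finite combination of $u^{i/2}$ and $u^{i-1/2}\log u$, $i\in\mathbb Z$, plus $O(u^{c_0})$. For such a function put
\[
\ZZ[\theta]=\frac{d}{ds}\Big|_{s=0}\frac{-1}{\Gamma(s)}\Big(\int_0^1+\int_1^\infty\Big)u^{s-1}\theta(u)\,du,
\]
where each integral is continued analytically.

\begin{definition}\label{def:torsion}
The \emph{torsion form} of a cusped family is $T=T(\ov E)=\ZZ[\theta]$.
\end{definition}

We shall prove that $T$ exists, is continuous, and is congruent to a smooth form. Without cusps it is the form of Bismut-K\"ohler, about which we use the following.

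\begin{theorem}[Bismut-K\"ohler, Gillet-R\"ossler-Soul\'e]\label{t:smooth}
If there are no cusps, $T$ is a smooth real form and
\[
dd^cT=\ch(R\pi_*\ov E)-\int_{X/S}\ch(\ov E)\td(-c_1(\ov\omega)).
\]
If the family comes from a flat projective morphism of arithmetic varieties, with data invariant under conjugation, then
\[
\ach(R\pi_*\ov E)-a(T)=\pi_*\big(\ach(\ov E)\aTd(\pi)\big)-a\Big(\pi_*\big(\ch(E)(\td\cdot R)(-c_1(\omega))\big)\Big).
\]
\end{theorem}

The first formula is \cite[Th.~3.9]{BK}. The second is \cite[Th.~3.2]{GRS}, which is phrased there with K\"ahler metrics and acyclic bundles. The anomaly formula \cite[Th.~3.10]{BK} and the compatibility of torsion forms with exact sequences \cite{Ma} give it this standard form (see \cite{MR}).

Finally we recall how singular metrics enter direct images, following \cite{BKK}. Choose a smooth function $\varphi$ on $X\setminus D$ such that $\varphi+F_0(t)$ is smooth near $D$. Multiply the squared norms of $L^{-1}$ and $E$ by $e^\varphi$ and $e^{m\varphi}$. This gives smooth hermitian bundles $\ov L_\varphi^{-1}$ and $\ov E_\varphi$. Put $\Upsilon(b)=\td(b-c_1(\ov L_\varphi))e^{mb}\ch(\ov E_\varphi)$. By definition,
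\begin{equation}\label{eq:loglog}
\begin{split}
\pi_*\big(\ach(\ov E)\aTd_{\log}\big)={}&\pi_*\big(\ach(\ov E_\varphi)\mathcal N\td(-\ac(\ov L_\varphi))\big)\\
&+a\Big(\int_{X/S}\varphi\,\frac{\Upsilon(dd^c\varphi)-\Upsilon(0)}{dd^c\varphi}\Big).
\end{split}
\end{equation}
In the coordinate $q$, the integrand and its derivatives along $S$ are $O(t^{-2}\log|t|)\,dt\,d\arg q$. The boundary terms in Stokes' formula are $O(|t|^{-1}\log|t|)$. Hence the integral is smooth, it commutes with $dd^c$, and the class does not depend on $\varphi$. The $\widehat\kappa_p$ are defined in the same way.

\section{Families of revolution}\label{s:rev}
\subsection{Separation of variables}
Let $\ov N$ be a hermitian line bundle on $S$ and $x=c_1(\ov N^{-1})$. On the complement of the zero section put $t=\log\|z\|^2$, so that $dd^ct=x$. On $\mathbb P(N\oplus\OO)$ we consider forms $\Omega=dd^cF(t)+\pi^*\beta_0$, where $F''>0$ and $\beta_0$ is a closed real $(1,1)$-form on $S$. We put $\tau=F'$ and $\phi=F''$. Then $\Omega^H=\tau x+\beta_0$, and the area form of the fibres is $d\tau\wedge d\arg z/2\pi$. The bundle $E$ will be $\pi^*\ov E_0\otimes\OO(k\sigma_\infty)$, with $\|1\|^2=e^{G(t)}$ on the second factor. We always take $F=F_0$ and $G=mF_0$ for $t\leq-20$.

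\begin{construction}\label{c:models}
\emph{i.} The family $P(\ov N,\beta_0,\ov E_0)$ has one cusp and $k=0$. For large $t$, $G$ is constant and $F-t$ is a smooth function of $e^{-t}$ with positive derivative at $0$. Such $F$ and $G$ are fixed once and for all.

\emph{ii.} The family $Y_k$, $k\geq0$, has two cusps, $\beta_0=0$ and $E_0$ trivial. For $t\geq20$ we take $F=F_0(-t)+t$ and $G=mF_0(-t)-kt$. At the second cusp, the data of Definition \ref{def:cusped} are $x_\infty=-x$, $\beta_\infty=x$ and $\ov E_\infty=\ov N^{-k}$.
\end{construction}

The horizontal distribution is that of the Chern connection of $N$. Hence $\nabla$ commutes with $\db$, $\db^*$ and $\mathsf h$. On the $\nu$-th Fourier mode, where the coefficients are $z^\nu$ times functions of $t$, $\nabla^2$ is the curvature of $\ov N^{-\nu}\otimes\ov E_0$. The other terms of \eqref{eq:B} add up to $e^{\mathsf h/2}\db e^{-\mathsf h/2}+e^{-\mathsf h/2}\db^*e^{\mathsf h/2}$. Put
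\[
dr=\sqrt\phi\,dt,\qquad f_\nu^2=\sqrt\phi\,e^{\nu t+G+\alpha\tau},\qquad A=f_\nu\,\partial_r\,f_\nu^{-1},
\]
and let $\Box_\nu(\alpha)=A^*A\oplus AA^*$ act on two copies of $L^2(dr)$, the second being odd. We obtain
\begin{equation}\label{eq:modes}
\theta=\ch(\ov E_0)\sum_{\nu\in\mathbb Z}e^{\nu x}\theta_\nu,\qquad
\theta_\nu(u)=\Tr_s\Big[\Big(N_V-\frac{\tau x+\beta_0}{u}\Big)e^{-u\Box_\nu(x/u)}\Big].
\end{equation}
From now on $x$ and $\beta_0$ are formal variables, and estimates are meant coefficient by coefficient.

\subsection{The heat kernel in the cusp}
In the first cusp put
\[
y=-t,\qquad u=2\hbar^2,\qquad v=\hbar y,\qquad \sw=\frac{\nu v}{2}+c\hbar+\frac{x}{2v},\qquad \sw'=v\partial_v\sw.
\]
For $\alpha=x/u$, the operators $uA^*A$ and $uAA^*$ become $-\hbar^2(v\partial_v)^2+\sw^2\mp\hbar\sw'$. Let $\mathsf b$ be the Brownian bridge on $[0,1]$ with generator $\partial^2$, and
\begin{equation}\label{eq:FK}
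K_\nu^\pm=\frac{1}{2\sqrt\pi\,\hbar}\,\mathbf E\exp\Big(-\int_0^1(\sw^2\mp\hbar\sw')(ve^{\hbar\mathsf b_s})\,ds\Big).
\end{equation}

\begin{lemma}\label{l:FK}
i. For $y\geq40$ and $u\leq1$, the two heat kernels on the diagonal, relative to $dy/y$, equal $K_\nu^\pm$ up to errors whose sum over $\nu$, with any polynomial weight, is $O(u^\infty y^{-\infty})$.

ii. The coefficient of $x^p$ in $\hbar e^{\nu x}K_\nu^\pm$ is $v^{-p}\mathsf k(\nu v,\hbar)$, where $\mathsf k$ is independent of $\nu$, smooth in $\hbar$, and of Schwartz class in its first variable.

iii. $\hbar K_\nu^\pm$ is invariant under $(v,\hbar)\mapsto(-v,-\hbar)$, and
\[
K_\nu^+-K_\nu^-=\pi^{-1/2}\sw'e^{-\sw^2}+O(\hbar^2).
\]
\end{lemma}
\begin{proof}
By the Gaussian off-diagonal estimates, passing to the Dirichlet problem on $\{y>20\}$ creates an error of the stated kind. The Dirichlet kernels are given by the Feynman-Kac formula \eqref{eq:FK}, restricted to the paths that stay in this region. The other paths have probability $O(\exp(-\log^2(y/20)/Cu))$. This proves \emph{i}.

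The exponent in \eqref{eq:FK} is a polynomial in $\nu v$, $x/v$ and $\hbar$, and so is $\nu x$. Its leading term in $\nu v$ is $-\frac14(\nu v)^2\int e^{2\hbar\mathsf b}$. The variables $\int e^{i\hbar\mathsf b}$, $i\in\mathbb Z$, have moments of all positive and negative orders, and $\int e^{\hbar\mathsf b}\leq(\int e^{2\hbar\mathsf b})^{1/2}$. Differentiation under the expectation gives \emph{ii}.

The invariance in \emph{iii} follows from the symmetry $\mathsf b\mapsto-\mathsf b$. Moreover
\[
K_\nu^+-K_\nu^-=\frac1{\sqrt\pi\,\hbar}\,\mathbf E\Big[e^{-\int\sw^2}\sinh\Big(\hbar\int\sw'\Big)\Big].
\]
If the function $\sw$ is kept fixed, the same symmetry shows that this is even in $\hbar$. Its value at $\hbar=0$ is $\pi^{-1/2}\sw'e^{-\sw^2}$.
\end{proof}

\begin{proposition}\label{p:model}
For the families of Construction \ref{c:models}, $\theta$ and the $\theta_\nu$ are defined and admissible. The torsion form of $P(\ov N,\beta_0,\ov E_0)$ is $\ch(\ov E_0)$ times a universal real power series in $x$ and $\beta_0$.
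\end{proposition}
\begin{proof}
In a cusp, the potential of a nonzero mode is at least $\nu^2y^2/C-C$. Thus $e^{-u\sH}$ is of trace class on the sum of the modes that are nonzero at every cusp. For the zero mode, the potential is $c^2/2$ plus a term decaying exponentially in $r$. By Duhamel's formula, its heat operator differs by a trace class operator from that of $-\partial_r^2+c^2/2$ on a half-line. Hence the finite parts exist.

For large $u$ we use the following remark. If two semigroups are $O(e^{-c_0u})$ in norm, and their difference is bounded in trace norm for $1\leq u\leq2$, then
\begin{equation}\label{eq:tele}
\text{their difference is }O(e^{-c_0u/2})\text{ in trace norm for }u\geq1.
\end{equation}
This follows from $\mathsf X^i-\mathsf Y^i=\sum_l\mathsf X^l(\mathsf X-\mathsf Y)\mathsf Y^{i-1-l}$. By Lemma \ref{l:op} below, whose proof is independent of this proposition, $e^{-u\sH}$ is the sum of a polynomial in $u$ of finite rank and an exponentially decaying semigroup. Comparison with the half-line gives the behaviour of $\theta$ and $\theta_\nu$ at infinity.

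For small $u$, a compact part of the fibre contributes the usual heat expansion. By Lemma \ref{l:FK}, a cusp contributes powers of $\hbar$ times integrals
\[
\int\chi(v/\hbar)\,v^{-p}\sum_\nu\mathsf k(\nu v,\hbar)\,\frac{dv}{v},
\]
where $\chi$ vanishes on $[0,40]$ and equals $1$ near infinity. By Poisson summation, the sum is $v^{-1}\int\mathsf k+O(v^\infty)$ as $v\to0$. It is $\mathsf k(0,\hbar)+O(v^{-\infty})$ as $v\to\infty$. Thus the integral has an expansion in powers of $\hbar$, except for a logarithm created by the finite part when $p=0$. That term is a multiple of $\hbar^{-1}e^{-c^2\hbar^2}\log\hbar$, which is allowed. A single $\theta_\nu$ is treated by Taylor expansion at $v=0$; by Lemma \ref{l:FK} \emph{iii}, logarithms occur only with odd powers of $\hbar$. The last assertion follows from \eqref{eq:modes}.
\end{proof}

\section{On the degeneracy of the torsion form}\label{s:deg}
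\subsection{Statement of the theorem}
Let $X$ be a cusped family, and put $P_j=P(\ov N_j,\beta_j,\ov E_j)$. For a quantity $Q$ attached to cusped families we write
\[
Q^{\rel}=Q(X)-\sum_jQ(P_j).
\]

\begin{construction}\label{c:cap}
Fix a smooth $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For $0<\eps\leq1/100$ put
\[
\phi_\eps(\tau)=\frac{\tau^2}{2}+\frac{\eps^2\tau}{\eps^2+\tau}\,\chi(\tau/\eps).
\]
Let $F_\eps$ be the solution of $F''=\phi_\eps(F')$ that equals $F_0$ for $t\geq-2/\eps$. Since $\phi_\eps(\tau)=\tau+O(\tau^2)$, it is a smooth function of $e^t$, with positive derivative at $0$.

For $w\in\CC^*$ put $\ell=\log|w|^2$. Fix a smooth increasing function $\eps(\ell)$, equal to $e^\ell$ for $\ell\leq-10$ and to $1/100$ for $\ell\geq-1$. On $X\times\CC^*$ let $\varphi=F_{\eps}(t)-F_0(t)$, extended by zero outside the $V_j$. Then $\Omega+dd^c\varphi$ is a smooth K\"ahler fibration over $S\times\CC^*$, and $e^{m\varphi}h$ is a smooth metric on $E$. We denote their torsion form by $\mathcal T$. The same construction applies to the $P_j$.
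\end{construction}

All estimates below are locally uniform on $S$, and forms on $\CC^*$ are measured in the frame $dw/w$, $d\ov w/\ov w$.

\begin{theorem}\label{t:deg}
For every cusped family, $\theta$ is defined and admissible, $T$ is continuous, and
\[
\mathcal T^{\rel}=T^{\rel}+O(|w|^{c_0})\qquad\text{as }w\to0.
\]
\end{theorem}

\subsection{Geometry of the caps}
We allow $\eps=0$, meaning the original data pulled back to $S\times\CC^*$. Constants will not depend on $\eps$. In the ends put $\tau=F_\eps'(t)$ and $\delta=\tau+\eps$. Extend $\delta$ to the rest of the fibre as a function bounded above and below. We identify the ends of $X$ and of the $P_j$ by $q$, and the bundles by radial parallel transport for $h^\circ$. Both identifications are isometries on the fibres.

By \emph{the data} we mean the complex structure of the total space, the K\"ahler fibration and the Chern connection of $E$. Let $\mathsf T$ be the curvature of the horizontal distribution, and $\mathsf S$ the Beltrami coefficient of the horizontal lifts.

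\begin{lemma}\label{l:geo}
i. The fibres have bounded area, and $|d\log\delta|\leq C$ on them. Every point has a coordinate disc on which $\delta$ is comparable to a constant, $\delta^{-2}$ times the metric has uniformly bounded geometry, and each derivative of the data is bounded by a power of $1/\delta$.

ii. In these discs, the data of $X$ and of $P_j$ differ by $O(\delta^\infty)$, with all derivatives.

iii. $\Omega^H$, its fibrewise differential, $\mathsf T$, $\mathsf S$ and the curvature of $E$ are bounded.
\end{lemma}
\begin{proof}
At fixed $\tau$, the derivatives $\partial_\ell^i\phi_\eps$, $i\geq1$, vanish for $\tau\geq\eps$ and are $O(\eps^{-2}\phi_\eps^2)$. Consider the Legendre transform $U=\tau t-F_\eps$. It satisfies $U_\tau=t$ and $U_{\tau\tau}=1/\phi_\eps$. Integrating from $\tau=\eps$, we get at fixed $\tau$, for $i\geq1$,
\begin{equation}\label{eq:ell}
\partial_\ell^it=O(1/\eps),\qquad \partial_\ell^iU=O(1),\qquad \partial_\ell^iF_\eps=O(1).
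\end{equation}

For $\tau\geq\eps^2$ we have $\phi_\eps\asymp\delta^2$, and the $(\phi_\eps\partial_\tau)^i\log\phi_\eps$, $i\geq1$, are bounded. There we use the coordinate $\log q$. For $\tau\leq2\eps^2$ we use $q/r_\eps$, where $r_\eps$ is the value of $\|q\|$ at $\tau=\eps^2$. With \eqref{eq:ell}, this proves \emph{i}.

If $z$ is a local holomorphic equation of $\sigma_j$, then $q=z(1+zb)$ under the induced trivialization of $N_j$, with $b$ smooth. A smooth form whose pull-back to $\sigma_j$ vanishes is $O(\|q\|)$ in the first kind of chart and $O(r_\eps)$ in the second. This applies to $\beta-\pi^*\beta_j$ and to the difference of the connections. Since $\|q\|\leq e^{-1/\delta}$, we obtain \emph{ii}.

It now suffices to check \emph{iii} on $P_j$. In its end,
\[
\Omega^H=\tau x_j+\beta_j-U_{\ell\ell}\,\frac{i}{2\pi}\frac{dw\wedge d\ov w}{|w|^2}.
\]
This is bounded by \eqref{eq:ell}. Its fibrewise differential, hence also $\mathsf T$, is bounded by $C\sqrt{\phi_\eps}\,(1+|\partial_\ell^2t|)=O(1)$. The horizontal lifts from $S$ are holomorphic on the fibres. The lift of $w\partial_w$ is $w\partial_w+(\partial_\ell t)z\partial_z$, whose Beltrami coefficient has modulus $|\partial_\ell\log\phi_\eps|=O(1)$. Finally, the Chern curvature of $E$ is that of $\ov E_j$ plus a constant multiple of $dd^cF_\eps=\Omega-\pi^*\beta_j$.
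\end{proof}

\subsection{Estimates for the heat operators}
At each point of the base, we regard $\sH$ as an operator on $L^2$ forms of the fibre, with coefficients in the exterior algebra of the base.

\begin{lemma}\label{l:op}
For $\varrho\in\mathbb R$ and $i\geq0$, with $C$ depending on $\varrho$ and $i$,
\begin{equation}\label{eq:wt}
\|\delta^\varrho\sH^ie^{-u\sH}\delta^{-\varrho}\|\leq Cu^{-i}e^{Cu}.
\end{equation}
There is a projector $\Pi$ commuting with $\sH$, of bounded norm and rank, such that $\sH\Pi$ is bounded and nilpotent and $\|e^{-u\sH}(1-\Pi)\|\leq Ce^{-c_0u}$.
\end{lemma}
\begin{proof}
Put $\mathcal R=\sH-\Box$ and $\|s\|_1=\|s\|+\|(\db+\db^*)s\|$. We claim that $\mathcal R$ is a first order operator with bounded symbol, and that
\begin{equation}\label{eq:form}
|\langle\mathcal Rs,s'\rangle|\leq C\big(\|s\|_1\|s'\|+\|s\|\,\|s'\|_1\big).
\end{equation}
Split the covariant differential of the total space as $d^V+\nabla^{\mathcal L}+i_{\mathsf T}$, where $\nabla^{\mathcal L}$ is the horizontal Lie derivative. On sections, $\nabla^{\mathcal L}=\nabla$. The horizontal flows preserve the area form. Hence on vertical $1$-forms $\nabla^{\mathcal L}=\nabla+\mathsf S$, where $\mathsf S$ exchanges the types. Sorting the square of the differential by bidegree gives
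\[
[\nabla,\db]=-\mathsf S\partial+O(1),\qquad \nabla^2=-\mathrm{pr}\,[d^V,i_{\mathsf T}]+O(1).
\]
Here $\mathrm{pr}$ projects onto $(0,*)$-forms, and the $O(1)$ are endomorphisms, bounded by Lemma \ref{l:geo} \emph{iii}. The operator $[\nabla,\db^*]$ is adjoint to the first one, up to sign.

The last term of $\mathsf B$ is a bounded endomorphism. Its bracket with $\nabla$ is also bounded, because $d\Omega=0$ implies $[\nabla,\mathsf h]=0$. Moreover $\|d^Vs\|+\|d^{V*}s\|\leq C\|s\|_1$. For sections this is the Bochner-Kodaira identity, and for $(0,1)$-forms both norms equal $\|\db^*s\|$. The claim follows.

Since $\log\delta$ is Lipschitz, $\delta^\varrho\sH\delta^{-\varrho}-\Box$ satisfies \eqref{eq:form} as well. These operators are therefore defined by uniformly sectorial forms, which gives \eqref{eq:wt} \cite[Ch.~VI and IX]{Kato}.

Next we show that the spectrum of $\Box$ lies in $\{0\}\cup[c_0,\infty)$. It is enough to consider sections. Let $s$ be supported in $\tau\leq\tau_1$, with $\tau_1$ small. The Bochner-Kodaira identity, $m\geq0$, $\phi_\eps\geq\tau^2/2$ and Hardy's inequality give
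\[
2\|\db s\|^2+\tfrac18\|s\|^2\geq\|d^Vs\|^2\geq\int\tau^2(\partial_\tau|s|)^2\,\Omega\geq\tfrac14\|s\|^2.
\]
Suppose that $\|s_i\|=1$, $s_i\perp H^0$ and $\|\db s_i\|\to0$, for convergent sequences of base points and of parameters $\eps_i$. A positive limit of the $\eps_i$ is excluded by the constancy of $\dim H^0$. If the limit is $0$, the last inequality keeps a fixed part of the mass of $s_i$ in a compact set. A subsequence then converges locally to a nonzero holomorphic $L^2$ section on the cusped fibre. Such a section has no poles, so it lies in $H^0$. It is also orthogonal to $H^0$, because the elements of $H^0$ have uniformly small tails. This is a contradiction. Similarly, square integrable holomorphic sections of $\omega\otimes E^\vee$ have no poles, so $\ker\Box\simeq H^0\oplus H^1$.

Finally, $\mathcal R$ raises the degree on the base. Thus
\[
(\lambda-\sH)^{-1}=\sum_i(\lambda-\Box)^{-1}\big(\mathcal R(\lambda-\Box)^{-1}\big)^i
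\]
is a finite sum, whose terms are controlled by \eqref{eq:form}. We take for $\Pi$ the Riesz projector at $0$, and conclude by contour integration.
\end{proof}

Write $K^X_\eps$ and $K^P_\eps$ for the kernels of $e^{-u\sH}$ on $X$ and on $\bigsqcup_jP_j$. We extend them by zero to the union of the two fibres, with their ends identified.

\begin{lemma}\label{l:ker}
There is $b\geq1$ with the following property. For every $\varrho\in\mathbb R$ there is $C$ such that, with $\Lambda=Cu^{-b}e^{Cu}$ and $K=K^X$ or $K^P$,
\begin{align}
|K_\eps(z,z')|&\leq\Lambda\,\delta(z)^{\varrho-b}\delta(z')^{-\varrho-b},\label{eq:k1}\\
|K^X_\eps-K^P_\eps|(z,z')&\leq\Lambda\,\delta(z)^{\varrho}\delta(z')^{\varrho},\label{eq:k2}\\
|K_\eps-K_0|(z,z)&\leq\Lambda\,\eps^\varrho\qquad\text{outside }\{\tau<\sqrt\eps\}.\label{eq:k3}
\end{align}
\end{lemma}
\begin{proof}
By Lemma \ref{l:geo} \emph{i} and interior regularity, any derivative of a section at $z$ is bounded by a power of $1/\delta(z)$ times the $L^2$ norms of finitely many $\sH^is$ on the disc around $z$. The same holds for $\sH^*$. Applying this in both variables to \eqref{eq:wt} gives \eqref{eq:k1}.

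Let $\sH$, $\sH'$ be two of our operators, and $\chi$ a cut-off supported where their fibres are identified. With $\mathsf E=\sH'\chi-\chi\sH$,
\[
\chi e^{-u\sH}-e^{-u\sH'}\chi=\int_0^ue^{-(u-u')\sH'}\,\mathsf E\,e^{-u'\sH}\,du'.
\]
Multiply on the left by $\sH'^i$ and on the right by $\sH^l$. For $u'\geq u/2$, let all the differential operators act on $e^{-u'\sH}$. For $u'\leq u/2$, let them act on the other factor, by taking adjoints. Each integrand can then be estimated by \eqref{eq:wt}, with a loss of fixed powers of $u$ and $\delta$, and with any weights.

For \eqref{eq:k2}, take $\chi$ supported in the ends and equal to $1$ for $t\leq-21$. By Lemma \ref{l:geo} \emph{ii}, the coefficients of $\mathsf E$ are $O(\delta^\infty)$ with all derivatives. Hence the product above stays bounded after multiplication by any negative power of $\delta$ on both sides. Interior regularity gives the bound for its kernel. The remaining terms, which contain $1-\chi$, are covered by \eqref{eq:k1}.

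For \eqref{eq:k3}, take $\chi=0$ on $\{\tau\leq\eps\}$ and $\chi=1$ outside $\{\tau\leq2\eps\}$. The two operators agree on the support of $\chi$, so $\mathsf E$ is supported where $\delta\asymp\eps$. We get the bound $\Lambda\,\eps^{-b}\delta(z)^{-b}(\eps/\delta(z))^{\varrho}$ for every $\varrho$. For $\delta(z)\geq\sqrt\eps$ this implies \eqref{eq:k3}.
\end{proof}

\subsection{Proof of Theorem \ref{t:deg}}
Put $\mathcal G_w(u)=\Tr_s[\mathsf Ne^{-u\sH}]^{\rel}$ for the capped data, and define $\mathcal G_0$ likewise for $\eps=0$. The operators $\mathsf N$ are bounded, and $\mathsf N^X-\mathsf N^P=O(\delta^\infty)$. By \eqref{eq:k2}, $\mathcal G_0$ is an absolutely convergent integral. In view of Proposition \ref{p:model}, the finite parts exist for $X$. Using \eqref{eq:k2} on $\{\tau<\sqrt\eps\}$ and \eqref{eq:k3} elsewhere, we get for every $\varrho$
\begin{equation}\label{eq:mid}
|\mathcal G_w(u)-\mathcal G_0(u)|\leq C\eps^\varrho u^{-b}e^{Cu}.
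\end{equation}

\emph{Step 1: large time.} Let $\mathsf Q_u=e^{-u\sH^X}-e^{-u\sH^P}$. For $u$ in a compact subset of $(0,\infty)$, Lemma \ref{l:ker} shows that $e^{-u\sH}\delta^{2b}$, $\delta^{2b}e^{-u\sH}$, $\delta^{-2b}\mathsf Q_u$ and $\mathsf Q_u\delta^{-2b}$ have bounded Hilbert-Schmidt norms. Since
\[
\mathsf Q_{2u}=e^{-u\sH^X}\mathsf Q_u+\mathsf Q_ue^{-u\sH^P},
\]
$\mathsf Q_u$ is bounded in trace norm for $1\leq u\leq2$. The same holds for $(\mathsf N^X-\mathsf N^P)e^{-u\sH^P}$. Apply \eqref{eq:tele} to the semigroups $e^{-u\sH}(1-\Pi)$. We find, uniformly in $w$ and also for $w=0$,
\[
\mathcal G_w(u)=J_w(u)+O(e^{-c_0u})\qquad(u\geq1),
\]
where $J_w$ is a polynomial of bounded degree.

Take $\varrho=1$ in \eqref{eq:mid}, and put $u_1=(4C)^{-1}\log(1/\eps)$. On $[u_1,2u_1]$ the polynomial $J_w-J_0$ is bounded by a positive power of $\eps$. Hence so are its coefficients. Use \eqref{eq:mid} for $u\leq u_1$ and the exponential decay for $u\geq u_1$. After decreasing $c_0$, this gives
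\[
(\mathcal G_w-J_w)-(\mathcal G_0-J_0)=O(\eps^{c_0}e^{-c_0u})\qquad(u\geq1).
\]

\emph{Step 2: small time.} Put $d=\dim S+2$. The capped fibres are closed surfaces whose geometry is bounded by powers of $1/\eps$. After rescaling, the usual heat expansion shows that for some $b'$
\[
\mathcal G_w(u)=\sum_{i=-1}^{d-1}g_i(w)u^i+O(\eps^{-b'}u^d)\qquad(u\leq1).
\]
Let $w'$ correspond to $\eps/2$, and compare the two expansions. By \eqref{eq:mid}, $\mathcal G_w-\mathcal G_{w'}=O(\eps^\infty u^{-b})$. Evaluating on $[\eps^M,2\eps^M]$, we obtain $g_i(w)-g_i(w')=O(\eps^{M-b'})$ for every $M$. The difference of the remainders is therefore both $O(\eps^\infty u^{-b})$ and $O(\eps^{-b'}u^d)$. A weighted geometric mean bounds it by $C\eps u^{d-1/2}$. Now sum over $\eps,\eps/2,\eps/4,\ldots$. It follows that $\mathcal G_w-\mathcal G_0$ is a Laurent polynomial with coefficients $O(\eps)$, plus $O(\eps u^{d-1/2})$.

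The component of type $(p,p)$ of $\theta^{\rel}$ is a constant times $u^{-p}\mathcal G$, with $p\leq d-1$. The two steps prove admissibility and the estimate of the theorem. Finally $T^{\rel}$ is a locally uniform limit of smooth forms, and the $T(P_j)$ are smooth. Hence $T$ is continuous. \qed

\section{The error term}\label{s:err}
Consider a cusped family that comes from a flat projective morphism of arithmetic varieties, with disjoint algebraic sections, an algebraic bundle $E$, and data invariant under conjugation. Since $\XX$ and $\BS$ are regular, $\pi$ is smooth along the sections, so $\sigma_j^*\mathcal N=1$. Put
\begin{align*}
\Err={}&\ach(R\pi_*\ov E)-a(T)-\pi_*\big(\ach(\ov E)\aTd_{\log}\big)\\
&+a\Big(\pi_*\big(\ch(E)(\td\cdot R)(-c_1(L))\big)\Big)-\sum_j\ach(\ov E_j)\eta(\widehat\psi_j).
\end{align*}

\begin{theorem}\label{t:err}
The form $T$ is congruent to a smooth form. There is a real power series $\Psi(x,\beta)$, depending only on $m$, such that for all these families
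\[
\Err=\sum_ja\big(\ch(\ov E_j)\Psi(x_j,\beta_j)\big).
\]
\end{theorem}
\begin{proof}
Take $\varphi$ as in Construction \ref{c:cap}. We first compare the characteristic classes of the capped and the cusped data.

\emph{Step 1: the cohomology.} Let $\gamma$ be the Bott-Chern form given by the linear path between the two $L^2$ metrics. It is a form on $S\times\CC^*$, and for fixed $w$
\[
\ach(R\pi_*\ov E)-\ach(R\pi_*\ov E_\varphi)=a(\gamma).
\]
The Gram matrices on $H^0$ differ by integrals over $\{\tau\leq\eps\}$, which has area $\eps$. By \eqref{eq:ell}, the integrands are bounded together with their derivatives. On the dual of $H^1$, they differ by integrals over the disc $\|q\|\leq e^{-1/\eps}$, which are $O(\eps^\infty)$ with their derivatives. Hence $\gamma=O(\eps)$, for $X$ and for the $P_j$.

\emph{Step 2: the Todd class.} The capped metric of $\omega^{-1}$ and the metric of $\ov L_\varphi$ define a smooth metric on $\OO(D)=\omega^{-1}\otimes L$. The function $\mathsf g=-\log\|1\|^2$ equals $F_\eps-\log\phi_\eps$ in the caps, and vanishes elsewhere. Write $\td(y+y')-\td(y)=y'\td[y,y']$, and note that $\td[0,-x]=\eta(x)$. For any arithmetic class $\widehat y$ with curvature form $y$,
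\[
\pi_*\big(\ac(\ov{\OO(D)})\,\widehat y\big)=\sum_j\sigma_j^*\widehat y+a\Big(\int_{X/S}\mathsf g\,y\Big).
\]
Combining this with \eqref{eq:loglog}, we get for fixed $w$
\begin{equation}\label{eq:todd}
\pi_*\big(\ach(\ov E_\varphi)\aTd(\pi)\big)-\pi_*\big(\ach(\ov E)\aTd_{\log}\big)-\sum_j\ach(\ov E_j)\eta(\widehat\psi_j)=a(\varpi),
\end{equation}
where
\[
\varpi=\sum_j\varpi_j+\int_{X/S}\Big(\mathsf g\ch(\ov E_\varphi)\td\big[-c_1(\ov L_\varphi),c_1(\ov{\OO(D)})\big]-\varphi\,\frac{\Upsilon(dd^c\varphi)-\Upsilon(0)}{dd^c\varphi}\Big).
\]
The form $\varpi_j$ arises as follows. Along $\sigma_j$, the bundles $\ov L_\varphi$, $\ov{\OO(D)}$ and $\ov E_\varphi$ are the trivial line, $\ov N_j$ and $\ov E_j$, with their metrics multiplied by universal functions of $w$. Then $\varpi_j$ is the Bott-Chern form of these scalar changes. It is the same for $X$ and $P_j$.

The same expression defines $\varpi$ on $S\times\CC^*$. By the Poincar\'e-Lelong formula, $dd^c\varpi$ is the Chern-Weil form of the left hand side of \eqref{eq:todd}. The integrand is supported in $\{t\leq-2/\eps\}$. As in Lemma \ref{l:geo} \emph{ii}, its values for $X$ and $P_j$ differ by $\|q\|$ times a polynomial in $|t|$ and $1/\eps$, relative to $dt\,d\arg q$. Hence $\varpi^{\rel}=O(\eps^\infty)$.

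\emph{Step 3: passage to the limit.} On $S\times\CC^*$ put
\[
\Xi=\mathcal T-T+\gamma+\varpi.
\]
By the first formula of Theorem \ref{t:smooth}, all the terms of $dd^c\Xi$ that involve the caps cancel. So $dd^c\Xi$ is the pull-back of a current on $S$. By Theorem \ref{t:deg} and the first two steps, $\Xi^{\rel}=O(|w|^{c_0})$. Letting $w\to0$, we conclude that $dd^c\Xi^{\rel}=0$.

For a smooth function $\rho$ of $\ell$ we then have
\[
dd^c\rho\wedge\Xi^{\rel}=-dd^c(\rho\,\Xi^{\rel})+\frac{i}{2\pi}\Big(\partial(\db\rho\wedge\Xi^{\rel})-\db(\partial\rho\wedge\Xi^{\rel})\Big).
\]
Choose $\rho$ vanishing for $\ell\geq0$, with $\rho''$ supported in $[-1,0]$ and of integral $1$. Then $\rho$ is affine for $\ell\leq-1$. Cut it off near $\ell=-\infty$ and integrate over $\CC^*$. Since $\Xi^{\rel}=O(e^{c_0\ell/2})$, all four integrals converge when the cut-off is removed. For $\ell\geq-1$ nothing depends on $w$, so the left hand side becomes $\Xi^{\rel}|_{w=1}$. Therefore
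\[
\Xi(X)|_{w=1}\equiv\sum_j\Xi(P_j)|_{w=1}.
\]

Each $\Xi(P_j)|_{w=1}$ is $\ch(\ov E_j)$ times a universal real series in $x_j$ and $\beta_j$. For the torsion forms this follows from \eqref{eq:modes} and Proposition \ref{p:model}. For $\gamma$ and $\varpi$ it follows from the rotational symmetry. In particular $T$ is congruent to a smooth form.

Finally apply the second formula of Theorem \ref{t:smooth} at $w=1$. It gives
\[
\Err=a(\Xi|_{w=1})+a\Big(\pi_*\big(\ch(E)\big[(\td\cdot R)(-c_1(L))-(\td\cdot R)(-c_1(\omega))\big]\big)\Big).
\]
Since $L=\omega(D)$, the last direct image is $\sum_j\ch(E_j)(\td\cdot R)(-x_j)/x_j$, which has the required shape.
\end{proof}

\section{The contribution of a cusp}\label{s:cusp}
We now determine $\Psi(x,0)$, using the families $Y_k$ of Construction \ref{c:models}. The operators $\Box_\nu$ and the functions $\theta_\nu$ make sense for $\nu\in\frac12\mathbb Z$. For $0\leq\nu\leq k$ put $I_\nu=\int f_\nu^2\,dr$, computed at $\alpha=0$, and put $I_\nu=1$ otherwise. Let $\Ein(x)=\int_0^x(1-e^{-s})\,ds/s$, so that $e^x\Ein(x)=\sum_{p\geq1}H_px^p/p!$.

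\subsection{The torsion of a Fourier mode}
\begin{proposition}\label{p:mode}
For $\nu\in\frac12\mathbb Z$ we have
\[
-\ZZ[\theta_\nu]=\log I_\nu+\se_\nu(x)+\se'_{k-\nu}(x),
\]
where the series $\se'_\nu$ do not depend on $k$, and
\[
\se_\nu(x)=c\sgn(\nu)\Big(\frac12\Ein(\nu x)-\log|\nu|\Big)\quad(\nu\neq0),\qquad \se_0=\frac12\log\big(2^m(2m+1)\big).
\]
If the finite part at the first cusp is taken with respect to $2\tau$ instead of $\tau$, then $\se_0$ increases by $c\log2$.
\end{proposition}
\begin{proof}
Near the second cusp, the operator depends on $\nu$ and $k$ only through $k-\nu$.

\emph{Step 1: the value at $x=0$.} Here $-\ZZ[\theta_\nu]=\log\det AA^*$. We use the method of Wronskians (compare \cite{Vo}). For $\lambda\geq0$ let $u_1,u_2$ be solutions of $(AA^*+\lambda)u=0$ that decay at the first and second cusp, and let $\mathrm{Wr}(\lambda)>0$ be their Wronskian. In the first cusp,
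\[
2(AA^*+\lambda)=-(y\partial_y)^2+\frac{\nu^2y^2}{4}+\Big(c+\frac12\Big)\nu y+\mu^2,\qquad \mu^2=c^2+2\lambda.
\]
With $\varkappa=-\sgn(\nu)(c+\frac12)$ and Whittaker's function $W_{\varkappa,\mu}$, we take
\[
u_1=\begin{cases}2^{(1-2\varkappa)/4}(|\nu|y)^{-1/2}W_{\varkappa,\mu}(|\nu|y),&\nu\neq0,\\ (\sqrt2\mu)^{-1/2}(y/2)^{-\mu},&\nu=0.\end{cases}
\]
We normalize $u_2$ in the same way.

The resolvent kernel on the diagonal is $u_1u_2/\mathrm{Wr}$, and $u_1u_2$ is the derivative of the Wronskian of $u_2$ and $\partial_\lambda u_1$, up to sign. Integrating, we find that the trace of the resolvent is $\partial_\lambda\log\mathrm{Wr}$. Indeed, for $\nu\neq0$ there is no boundary term, since the leading behaviour of $u_1$ is independent of $\lambda$. For $\nu=0$, the factors $(\sqrt2\mu)^{-1/2}$ and $2^\mu$ absorb its finite part. Thus $\log\det(AA^*+\lambda)-\log\mathrm{Wr}(\lambda)$ is constant.

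As $\lambda\to\infty$, the heat expansion shows that $\log\det$ is a combination of $\sqrt\lambda\log\lambda$, $\sqrt\lambda$ and $\log\lambda$, plus $o(1)$. The same is true of $\log((2\sqrt\lambda)^{1/2}u_i)$ at a fixed point of the cusp. For $\nu\neq0$ this follows from Stirling's formula and
\[
W_{\varkappa,\mu}(y)\sim\frac{\Gamma(2\mu)}{\Gamma(\frac12+\mu-\varkappa)}\,y^{1/2-\mu}\qquad(\mu\to\infty);
\]
the power of $2$ in $u_1$ cancels the constant term. On compact sets $u_i'/u_i=\pm\sqrt\lambda+O(\lambda^{-1/2})$. So $\log\mathrm{Wr}$ has no constant term either, and $\det AA^*=\mathrm{Wr}(0)$.

In the first cusp $f_\nu=(y/\sqrt2)^{-c}e^{-\nu y/2}$. At $\lambda=0$ the solutions are spanned by $f_\nu^{-1}$ and $f_\nu^{-1}\int f_\nu^2dr$, where the integral starts from the cusp if $\nu\geq0$. Comparing with $W_{\varkappa,\mu}(y)\sim y^\varkappa e^{-y/2}$ as $y\to\infty$, we obtain
\[
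u_1=\begin{cases}|\nu|^{c}f_\nu^{-1},&\nu<0,\\ (\sqrt2c)^{1/2}2^{c/2}f_\nu^{-1}\int f_\nu^2dr,&\nu=0,\\ \nu^{-c}f_\nu^{-1}\int f_\nu^2dr,&\nu>0.\end{cases}
\]
In each case the constant is $e^{\se_\nu(0)}$. As $k\geq0$, one of $\nu$ and $k-\nu$ is non-negative. The Wronskian is thus $I_\nu$ times the product of the two constants. Replacing $\tau$ by $2\tau$ replaces $(y/2)^{-\mu}$ by $(y/4)^{-\mu}$, which proves the last assertion.

\emph{Step 2: variation in $x$.} We have $\partial_\alpha A=\frac12[\tau,A]$ and $\partial_\alpha A^*=-\frac12[\tau,A^*]$. Cyclicity of the trace gives
\[
\partial_\alpha\Tr_s[N_Ve^{-u\Box_\nu(\alpha)}]=u\partial_u\Tr_s[\tau e^{-u\Box_\nu(\alpha)}].
\]
The underlying integration by parts leaves a boundary term only at an end where the mode is zero and $\tau$ does not tend to $0$. This happens only at the second cusp, for $\nu=k$. That term is computed from the limiting operator with constant coefficients, so we may include it in $\se'_0$. Apart from it,
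\[
\partial_x\theta_\nu=u\partial_u\mathsf M,\qquad \mathsf M(u)=u^{-1}\Tr_s[\tau e^{-u\Box_\nu(x/u)}].
\]
Since $\mathsf M=O(1/u)$ at infinity, $\partial_x\ZZ[\theta_\nu]$ is the constant term of $\mathsf M$ at $u=0$.

In dimension one, a compact interval contributes only odd powers of $\hbar$ to this expansion. So does the first cusp when $\nu=0$, since the potential is then bounded and $\tau$ is integrable. The second cusp contributes a series depending only on $k-\nu$.

Let $\nu\neq0$. In the first cusp $\tau/u=1/(\hbar v)$, so its contribution is
\[
\int\chi(v/\hbar)\,\frac{K_\nu^+-K_\nu^-}{\hbar v}\,\frac{dv}{v},
\]
with $\chi$ as in the proof of Proposition \ref{p:model}. Write $\chi=1-(1-\chi)$, and take Hadamard finite parts at $v=0$. By Lemma \ref{l:FK} \emph{iii}, the expansion of the fraction contains only monomials $v^i\hbar^l$ with $i+l$ odd. Hence the term with $1-\chi$ gives only odd powers of $\hbar$, possibly multiplied by $\log\hbar$. The constant term is therefore
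\[
\frac1{\sqrt\pi}\,\partial_\hbar\big|_{\hbar=0}\,\mathrm{FP}\!\int_0^\infty e^{-\sw^2}\partial_v\sw\,\frac{dv}{v}
=\frac{c}{\sqrt\pi}\,e^{-\nu x/2}\,\mathrm{FP}\!\int_0^\infty e^{-\nu^2v^2/4-x^2/4v^2}\,\frac{dv}{v^2}.
\]
We have used $\partial_\hbar\sw=c$ and integrated by parts. The last finite part equals
\[
\sum_{i\geq0}\frac{(-x^2/4)^i}{2\,i!}\,\Gamma\Big(-i-\frac12\Big)\Big(\frac{|\nu|}{2}\Big)^{2i+1}=-\sqrt\pi\,\frac{\sinh(|\nu|x/2)}{x}.
\]
So the first cusp contributes $-c\sgn(\nu)(1-e^{-\nu x})/2x=-\partial_x\se_\nu$, as required.
\end{proof}

\subsection{Summation over the modes}
Suppose that the distribution $\sum_lc_le^{il\vartheta}$ on the circle is continuous near $\vartheta=\pi$. We denote its value there by $\sum^*(-1)^lc_l$. This is Abel summation, and it is invariant under translation of the index.

\begin{lemma}\label{l:abel}
We have
\[
\ZZ\Big[\sum_{l\in\mathbb Z}(-1)^le^{lx/2}\theta_{l/2}\Big]=\sum\nolimits^*(-1)^le^{lx/2}\ZZ[\theta_{l/2}].
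\]
\end{lemma}
\begin{proof}
Fix the degree in $x$ and a large integer $M$, and consider
\[
(1-e^{i\vartheta})^M\sum_le^{il\vartheta}e^{lx/2}\theta_{l/2}(u).
\]
The sum is a supertrace on the double cover of the fibre, twisted by the rotation of angle $\vartheta$. We claim that the product is admissible uniformly in $\vartheta$, with continuous coefficients.

For large $u$, this is proved as in Proposition \ref{p:model}. For small $u$ and $|\vartheta|\leq\pi$, a compact part contributes $O(|\vartheta|^Mu^{-C}e^{-c_0\vartheta^2/u})=O(u^{M/2-C})$. In a cusp, the factor $(1-e^{i\vartheta})^M$ replaces the terms $\mathsf k(lv/2,\hbar)$ by their $M$-th differences in $l$. The resulting sum is $O(v^{M-1})$ as $v\to0$, uniformly in $\vartheta$, and so are its derivatives in $\hbar$. The cut-off $\chi(v/\hbar)$ can then be removed at the cost of $O(\hbar^{M-C})$, and Taylor expansion in $\hbar$ proves the claim.

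Consequently $\ZZ$ commutes with taking Fourier coefficients of this product, and gives a continuous function of $\vartheta$. Evaluate it at $\pi$ and divide by $2^M$.
\end{proof}

The part that comes from the first cusp can be summed explicitly. For $\nu\neq0$,
\[
e^{\nu x}\se_\nu(x)=c\sgn(\nu)\sum_{p\geq0}\Big(\frac{H_p}2-\log|\nu|\Big)\frac{(\nu x)^p}{p!},\qquad H_0=0.
\]
The even powers cancel between $\nu$ and $-\nu$. For the odd ones we use $\sum_{l\geq1}(-1)^{l+1}(l/2)^{-s}=(2^s-2)\zeta(s)$ and its derivative at $s=-p$. Since $\eta(x)=\frac12+\sum_{p\text{ odd}}\zeta(-p)x^p/p!$, we find
\begin{equation}\label{eq:sum}
\sum\nolimits^*(-1)^{l+1}e^{lx/2}\se_{l/2}=\Phi_m(x/2)-2\Phi_m(x)+c\log2\,\big(2\eta(x/2)-1\big).
\end{equation}

\subsection{Proof of Theorem A}
Take $\BS=\mathbb P^d_{\mathbb Z}$ and $\ov N=\OO(-2)$ with the Fubini-Study metric, and put $\widehat x=\ac(\ov N^{-1})$. Let $Y=Y_k$. Let $Y'=\mathbb P(\OO(-1)\oplus\OO)\to Y$ be the squaring map, and give $Y'$ the pull-backs of $\Omega$ and $\ov E$. On $Y'$ we have $t=2t'$ and $F_0(t)=F_0(t')-\log4$. So $Y'$ is again a cusped family, and its Fourier modes are the $\nu\in\frac12\mathbb Z$.

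Write $\approx$ for equality modulo $e^{kx}$ times a Laurent series in $x$ independent of $k$. By Theorem \ref{t:err}, $\Err(Y')-2\Err(Y)$ is the image under $a$ of a series
\begin{equation}\label{eq:lhs}
\approx\Psi(x/2,0)-2\Psi(x,0).
\end{equation}
We now compute it from the definition of $\Err$. On both families $L$ is trivialized by the logarithmic differential of the fibre coordinate. Hence the terms containing $R$ vanish, and there remain four contributions.

\emph{The direct images.} On $Y$ the direct image is the orthogonal sum of the $\ov N^{-\nu}$, for integers $0\leq\nu\leq k$, with squared norms multiplied by $I_\nu$. On $Y'$ half-integers also occur, and the factors are $2I_\nu$. The contribution is
\[
\sum_{l=0}^{2k}(-1)^{l+1}\big(e^{l\widehat x/2}-a(e^{lx/2}\log I_{l/2})\big)-a\Big(\log2\sum_{l=0}^{2k}e^{lx/2}\Big).
\]

\emph{The Todd classes.} The Euler field of $Y'$ is twice the pull-back of that of $Y$. So $-\ac(\ov L)$ on $Y'$ is the pull-back of the same class on $Y$, minus $a(\log4)$. We have $\td'(0)=\frac12$ and $\pi_*\ch(E)=(e^{kx}-1)/x$ on $Y$. By the projection formula, the contribution is $a(2\log2\,(e^{kx}-1)/x)$.

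\emph{The sections.} On $Y'$ the metrics $h^\circ$ are multiplied by $4^{-m}$. The contribution is
\begin{align*}
&2\eta(\widehat x)-\eta(\widehat x/2)+e^{k\widehat x}\big(2\eta(-\widehat x)-\eta(-\widehat x/2)\big)\\
&\qquad-a\Big(m\log4\,\big(\eta(x/2)+e^{kx}\eta(-x/2)\big)\Big).
\end{align*}

\emph{The torsion forms.} On $Y'$ the area enclosed by a horocycle is $2\tau$. We apply Lemma \ref{l:abel} and Proposition \ref{p:mode}. The terms $\se'$ are summable because all the others are, and their sum is $\approx0$ by translation of the index. With \eqref{eq:sum}, and the additional $c\log2$ from the zero mode of $Y'$,
\begin{align*}
2T(Y)-T(Y')\approx{}&\sum_{l=0}^{2k}(-1)^{l+1}e^{lx/2}\log I_{l/2}\\
&+\Phi_m(x/2)-2\Phi_m(x)+2c\log2\;\eta(x/2).
\end{align*}

To add these up, use the identity
\[
\sum_{\nu=0}^ke^{\nu x}=\eta(x)+e^{kx}\eta(-x)+\frac{e^{kx}-1}{x}
\]
for $(k,x)$ and for $(2k,x/2)$. It shows that the terms in $\widehat x$ cancel. It also shows that the multiples of $\log2$ in the first three contributions add up to $\approx-(2m+1)\log2\;\eta(x/2)$. As $2c=2m+1$, this cancels the last term above. The terms $\log I_{l/2}$ cancel too. Therefore $\Err(Y')-2\Err(Y)$ is the image of a series
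\begin{equation}\label{eq:rhs}
\approx\Phi_m(x/2)-2\Phi_m(x).
\end{equation}

The map $a$ is injective on real polynomials in $x$ of degree at most $d$, as one sees by intersecting with powers of $\widehat x$. Since $d$ is arbitrary, the series in \eqref{eq:lhs} and \eqref{eq:rhs} are equal. Put $\Gamma_0=\Psi(\cdot,0)-\Phi_m$. We have shown that
\[
\Gamma_0(x/2)-2\Gamma_0(x)=e^{kx}\Gamma_1(x)
\]
for all $k\geq0$, with $\Gamma_1$ independent of $k$. Taking $k=0$ and $k=1$ gives $\Gamma_1=0$. Since $2^{-p}\neq2$ for $p\geq0$, it follows that $\Gamma_0=0$.

In the situation of Theorem A we have $\beta_j=0$ and $\ov E_j=\sigma_j^*\ov\xi$. The theorem is now the statement of Theorem \ref{t:err}. \qed

\begin{remark}
The metric need not be hyperbolic away from the cusps. The proof applies to every arithmetic cusped family with $\beta_j=0$, with $\ov E_j$ in place of $\sigma_j^*\ov\xi$.
\end{remark}

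\begin{remark}\label{rem:one}
Let $E=\OO$, and let $U$ be a punctured fibre with hyperbolic laplacian $\Delta$. By the Selberg trace formula \cite[Ch.~10]{Iw}, each cusp contributes to the regularized determinant of $\Delta+s(s-1)$ on functions the factor
\[
(4\pi)^{1/2-s}\sqrt{\pi(2s-1)}\big/\Gamma(s+\tfrac12).
\]
At $s=1$ it equals $\pi^{-1/2}$. Passing to $\Box=\Delta/2$ on $(0,1)$-forms multiplies the determinant by $2^{(g+2-n)/3}$. Hence $e^{-T^{(0)}}=E(g,n)Z'(U,1)$, where $Z$ is the Selberg zeta function and $E(g,n)$ is the constant of \cite[Sec.~2]{F1}. As $\Phi_0(0)=0$, the part of degree one of Theorem A is the formula of \cite[Th.~A]{F1}. This comparison was not used in the proof.
\end{remark}

\section{The arithmetic Mumford formula}\label{s:mum}
\begin{proof}[Proof of Theorem B]
Apply Theorem A to $E=L^{-m}$. By duality, $R^1\pi_*E$ is isometric to $\ov{\mathbb E}_m^{\vee}$. The sheaf $\pi_*E$ vanishes for $m\geq1$. For $m=0$ it is trivial with a constant metric, and contributes only in degrees $0$ and $1$. So the component of degree $p\geq2$ of $\ach(R\pi_*\ov E)$ is $(-1)^{p+1}\ach_p(\ov{\mathbb E}_m)$.

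Consider the exact sequence $0\to\Omega^1_{\XX/\BS}\to\omega\to\omega|_Z\to0$. Mumford's computation \cite[\S5]{Mum} gives
\[
\mathcal N=1+\iota_*\sum_{p\text{ odd}}\frac{B_{p+1}}{(p+1)!}\,\frac{\psi_+^p+\psi_-^p}{\psi_++\psi_-}.
\]
This computation takes place in the Chow group with supports in $Z$, which maps to $\ACH^*(\XX)_{\mathbb Q}$ because $Z_{\mathbb Q}$ is empty. The residue trivializes $L^2$ on $Z$, so $\ac(\ov L)(\mathcal N-1)=0$. Moreover
\[
\td(-y)e^{-my}=\sum_{i\geq0}(-1)^iB_i(m+1)\frac{y^i}{i!}.
\]
It follows that the component of degree $p$ of $\pi_*(\ach(\ov E)\aTd_{\log})$ is
\[
(-1)^{p+1}\frac{B_{p+1}(m+1)}{(p+1)!}\,\widehat\kappa_p+\frac{B_{p+1}}{(p+1)!}\,\Delta_p.
\]
The coefficient of $x^p$ in $\eta$ is $-B_{p+1}/(p+1)!$, which vanishes for even $p\geq2$. Since $R$ is odd, the remaining terms of Theorem A contribute the image under $a$ of
\[
(-1)^{p+1}\kappa_{p-1}\sum_{i=1}^p\frac{r_iB_{p-i}(m+1)}{(p-i)!}+\Big(m+\frac12\Big)r_{p-1}\sum_j\psi_j^{p-1}.
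\]
Multiply by $(-1)^{p+1}$, and note that $r_{p-1}=0$ for odd $p$. This gives the formula.
\end{proof}

\begin{remark}
For $m=0$ and $p$ even, Theorem B reads
\[
\ach_p(\ov{\mathbb E}_0)+a(T^{(p-1)})=\frac{r_{p-1}}2\,a\Big(\kappa_{p-1}-\sum_j\psi_j^{p-1}\Big).
\]
By Mumford's formula, the class on the right is a multiple of $\ch_{p-1}(\mathbb E_0)$. This is the shape of the formulas of Maillot-R\"ossler for Hodge bundles \cite{MR}. The cusp term $\frac12R(\psi_j)$ is exactly what is needed to produce it.
\end{remark}

\end{document}
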